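\documentclass{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{On Bogomolny--Schmit superscars in polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a plane polygon and let $\{u_j\}$ be an orthonormal basis of its Dirichlet or Neumann eigenfunctions. Bogomolny and Schmit predicted that, for rational $P$, some of the $u_j$ stay concentrated along bands of periodic billiard trajectories at arbitrarily high energy. We prove that in almost every right-angled polygon each oblique band carries a positive part of the mass of some quantum limit. We also prove that a subsequence of the densities $u_j^2$ fails to equidistribute in almost every $n$-gon with prescribed rational angles ($n\ge4$), and in almost every polygon that has a periodic trajectory. In particular, quantum unique ergodicity fails in almost every acute triangle. The eigenvalues are not monotone under the available deformations, and we replace monotonicity by a bound for the sum of squares of their Hadamard variations.
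\end{abstract}

\maketitle

\section{Introduction}
Most eigenfunctions of a polygon are expected to be uniformly distributed in it. Up to a subsequence of density zero, this is known when the billiard is ergodic (Zelditch and Zworski \cite{ZZ}) and when the angles are rational multiples of $\pi$ (Marklof and Rudnick \cite{MR}). Both theorems leave open whether exceptional subsequences actually occur.

In 2004 Bogomolny and Schmit \cite{BS} found numerically that many eigenfunctions of rational polygons resemble waves running along a band of parallel periodic trajectories. They argued that these \emph{superscars} survive in the high energy limit. Such states were then observed in a rectangular microwave billiard with a barrier \cite{BD}. On the rigorous side, Friedland and Uebersch\"ar \cite{FU1,FU2} constructed \emph{quasimodes} that concentrate on finitely many directions. A quasimode, however, may be spread over an unbounded number of eigenfunctions, none of which is scarred.

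For true eigenfunctions the closest result is that of Hassell \cite{Has}, including his appendix with Hillairet. It concerns domains with a rectangular part, such as the stadium. For almost every length of the rectangle, some quantum limit charges the bouncing ball trajectories. Han \cite{Han} recently deduced that the eigenfunctions of almost every stadium also fail to equidistribute in physical space. Hassell's proof uses the fact that lengthening the rectangle preserves the period of these trajectories and moves all the eigenvalues in one direction. Such a deformation is not available for an oblique band in an L-shaped billiard, or for the Fagnano trajectory in a triangle. To our knowledge no scarring theorem was known in these situations, apart from special polygons with explicit trigonometric eigenfunctions.

Here we prove three results for almost all values of the parameters. Right-angled billiards have superscars along \emph{all} oblique bands. The exceptional subsequence in the Marklof--Rudnick theorem is present for any choice of $n\ge4$ rational angles. Finally, a general polygon with a periodic trajectory has eigenfunctions that do not equidistribute.

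Kokotov and Korikov \cite{KK} computed the variation of the determinant of a polygon. They sum the Hadamard variations of individual eigenvalues, pass to the flat Schottky double, and use a closed $1$-form built from an eigenfunction to get away from the vertices. We also use Hadamard variations, the double and this form, and we estimate the \emph{second} variation of the trace of a convex function of the resolvent. This bounds the sum of squares of the Hadamard variations in a spectral window of fixed width, whatever their signs. A similar use of convexity appears in the Wegner estimate of Erd\H{o}s and Hasler \cite{EH} for random magnetic fields.

As in \cite{Has}, a window with few eigenvalues around the energy of a quasimode produces a scar. The new point is that a crowded window is just as useful. On the unfolding of a rational polygon, differentiation commutes with the Laplacian up to finitely many conditions at the vertices, and in a crowded window these conditions cost nothing. The vanishing of the Hadamard variation then holds in each direction separately, which forces concentration.

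Let us state what is not proved. We obtain a positive fraction of the mass on the band, and we do not show that it can be the whole mass. For rational polygons that are not right-angled, we locate a positive mass on a set of directions of dimension at most $1/2$ rather than on a finite set. The method needs a parameter, so it says nothing about an individual polygon such as a rational triangle.

\section{Hadamard formula, quantum limits and the main results}
\subsection*{The double and the unfolding.}
A polygon $P\subset\mathbb C$ is a domain bounded by a simple closed broken line with vertices $v_1,\dots,v_n$ and with no angle equal to $\pi$. Its area is $|P|$. It is \emph{rational} if its angles belong to $\pi\mathbb Q$, and \emph{right-angled} if its sides are parallel to the coordinate axes. We consider three kinds of families $P_t$:
\begin{itemize}
\item[(F1)] all $n$-gons, parametrized by their vertices;
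\item[(F2)] rational $n$-gons with prescribed directions of the sides, parametrized by the signed distances $h_1,\dots,h_n$ from the origin to the lines of the sides;
\item[(F3)] the images of one right-angled polygon under $(x_1,x_2)\mapsto(tx_1,x_2)$, $t>0$. In this case we also allow holes and slits with sides parallel to the axes.
\end{itemize}

The Schottky double $X$ of $P$ is a closed flat surface with conical points. For rational $P$, the linear parts of the reflections in the sides generate a finite dihedral group $G$. The copies $gP$, $g\in G$, glue to a translation surface, the \emph{unfolding} of $P$ (see \cite{MT}). In cases (F2), (F3) we let $Y$ be the unfolding. In case (F1) we put $Y=X$ and $G=\mathbb Z/2$. Let $Y^\circ$ be $Y$ with all the preimages of the vertices removed, and let $\Delta\ge0$ be the Friedrichs Laplacian on $Y$.

Throughout, $\{u_j\}$ is any real orthonormal basis of Dirichlet or of Neumann eigenfunctions of $P$. We extend the $u_j$ to $Y$ by reflections and normalize them in $L^2(Y)$. They become eigenfunctions of $\Delta$ and span the space $\{u:u\circ g=\epsilon(g)u\}$. Here $\epsilon$ is the orientation character in the Dirichlet case and $\epsilon=1$ in the Neumann case.

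Periodic trajectories are assumed to avoid the vertices. Such a trajectory lifts to a closed geodesic $\gamma\subset Y^\circ$, and its \emph{length} is the least period of $\gamma$. It belongs to a maximal continuous family of parallel periodic trajectories. The closure in $\overline P\times S^1$ of this family, run in both directions, is its \emph{band}. A band has Liouville measure zero.

\subsection*{Hadamard formula and the closed form.}
Let $x=x_1+ix_2$ be a flat coordinate and let $u$ be real with $\Delta u=\lambda u$. As observed in \cite{KK}, the form
\[\omega=4(\partial_xu)^2dx-\lambda u^2d\bar x\]
is closed. By the Stokes formula for $A\omega$, the Hadamard variation $-\int_{\partial P}(\partial_\nu u)^2(A\cdot\nu)\,dl$ of a Dirichlet eigenvalue under the shift vector $A$ equals $-\int_P\mathcal T_A(u)$, where
\[\mathcal T_A(u)=2\Re\big(4(\partial_xu)^2\partial_{\bar x}A+\lambda u^2\partial_xA\big)=2\nabla u\cdot\nabla_{\nabla u}A-(|\nabla u|^2-\lambda u^2)\operatorname{div}A .\]
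We work with this area integral, which makes sense for all angles and both boundary conditions. Since $d\omega=0$,
\begin{equation}\label{stress}
\int_Y\mathcal T_A(u)=0
\end{equation}
for every smooth vector field $A$ with compact support in $Y^\circ$. As $u\in H^1(Y)$, a cut-off extends \eqref{stress} to smooth fields on $Y^\circ$ that have bounded derivative and tend to zero at the vertices.

\subsection*{Quantum limits.}
We use the following standard facts (\cite{Zw}, Chapter 5). Every subsequence of $\{u_j\}$ has a further subsequence along which
\[\langle\operatorname{Op}_{\hbar}(a)u_j,u_j\rangle\to\int a\,d\mu,\qquad \hbar=\lambda_j^{-1/2},\quad a\in C_c^\infty(T^*Y^\circ).\]
The \emph{quantum limit} $\mu$ is a positive measure on the bundle of unit vectors $(x,e)$, $e=e^{i\theta}$. It satisfies $e\cdot\nabla_x\mu=0$ in flat charts. By interior elliptic estimates, the convergence also holds for semiclassical differential operators with coefficients compactly supported in $Y^\circ$. The measure $\mu$ is invariant under $G$ and, since the $u_j$ are real, under $e\mapsto-e$. It gives no mass to the transversal vectors based on the sides, so it can be folded to a measure on $\overline P\times S^1$. We denote the latter by the same letter.

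\subsection*{The main results.}
We say that a property holds for a \emph{typical} member of a family if the set of parameters where it fails has Lebesgue measure zero and is meagre. The exceptional sets below depend neither on the boundary condition nor on the basis.

\begin{theorem}\label{thA}
{\rm(i)} For a typical billiard of a family {\rm(F3)} and each of its periodic trajectories, with direction $\theta_0$, some quantum limit gives positive mass to the directions $\pm\theta_0,\ \pi\pm\theta_0$.

{\rm(ii)} For a typical polygon of a right-angled family {\rm(F2)} and each of its periodic trajectories not parallel to the sides, some quantum limit gives positive mass to the band of this trajectory.
\end{theorem}

Part (i) covers the barrier billiards. The periodic directions of a rational polygon are dense in the circle by a theorem of Masur (see \cite{MT}), so each of these billiards has infinitely many scarred directions.

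For rational $P$, let $\mathcal E\subset S^1$ be the set of directions in which the flow on $Y$ has a saddle connection (a segment joining two vertices) or is not uniquely ergodic. This set has measure zero \cite{KMS} and Hausdorff dimension at most $1/2$ \cite{Ma}.

\begin{theorem}\label{thB}
A typical polygon of any family {\rm(F2)} with $n\ge4$ has a quantum limit $\mu$ such that $\mu(\overline P\times\mathcal E)>0$ and the projection of $\mu$ to $\overline P$ is not the normalized area.
\end{theorem}

\begin{theorem}\label{thC}
Let $n\ge3$. A typical $n$-gon either has no periodic trajectory or has a quantum limit whose projection to $\overline P$ is not the normalized area.
\end{theorem}

Every acute triangle has the Fagnano periodic trajectory, and every obtuse triangle with angles at most $100^\circ$ has a periodic trajectory \cite{Sch}. So quantum unique ergodicity fails for a typical triangle with angles at most $100^\circ$. Ergodic triangles form a residual set \cite{KMS} and are quantum ergodic \cite{ZZ}. Hence a Baire generic acute triangle is ergodic and quantum ergodic, but not quantum uniquely ergodic.

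Section \ref{secQL} contains preliminaries on quantum limits. In Section \ref{secW} we sum the Hadamard variations over a spectral window. In Section \ref{secAlt} we attach a sequence of eigenfunctions to a periodic trajectory. The theorems are deduced in Sections \ref{secC}--\ref{secB}. A topological lemma is left to the Appendix.

\section{Quantum limits on a flat conical surface}\label{secQL}
\subsection*{No mass at the vertices.}
\begin{lemma}\label{vertex}
Let $B_r$ be the $r$-neighborhood of a vertex of $Y$. Then
\[\limsup_{j\to\infty}\int_{B_r}\big(u_j^2+\lambda_j^{-1}|\nabla u_j|^2\big)\le Cr.\]
In particular, quantum limits are probability measures.
\end{lemma}
\begin{proof}
For a Lipschitz function $\zeta$ on $Y$ we have
\begin{equation}\label{equi}
\int\zeta\,(|\nabla u_j|^2-\lambda_ju_j^2)=-\int u_j\nabla u_j\cdot\nabla\zeta=O_\zeta(\lambda_j^{1/2}).
\end{equation}
Let $s$ be the distance to the vertex. Fix a small $r_0$ and let $3r<r_0$. Choose a smooth $F\ge0$ that is nondecreasing on $[0,r_0]$, equals $s/r$ for $s\le r$ and equals $2$ on $[3r,r_0]$. For $s\ge r_0$ let it be independent of $r$, and zero for $s\ge2r_0$. The derivative of the field $A=F(s)\partial_s$ is symmetric with eigenvalues $F'$ and $F/s$, and $\operatorname{div}A$ is Lipschitz. So \eqref{stress} and \eqref{equi} give
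\[r^{-1}\int_{B_r}|\nabla u_j|^2\le C\lambda_j+O_r(\lambda_j^{1/2}).\]
The bound for $u_j^2$ follows from \eqref{equi} with $1_{B_r}\le\zeta\le1_{B_{2r}}$.
\end{proof}

\subsection*{Limits with uniform projection.}
The next lemma is a polygonal counterpart of the results of \cite{Han}. The recursion in its proof goes back to \cite{GK}.

\begin{lemma}\label{uniform}
Suppose that a quantum limit $\mu$ projects to the normalized area $dS$ on $Y$. If $Y$ is the unfolding, then $\mu=dS\otimes\rho$ for a measure $\rho$ on $S^1$. If $P$ is not rational, then $\mu$ is the Liouville measure.
\end{lemma}
\begin{proof}
In a flat chart, let $m_l\,dS$ be the projection of $e^{-il\theta}\mu$. Then $|m_l|\le1$, $m_0=1$, $m_{-l}=\overline{m_l}$, and $m_l=0$ for odd $l$. The equation $e\cdot\nabla_x\mu=0$ reads
\[\partial_xm_l+\partial_{\bar x}m_{l+2}=0.\]
If $m_l$ is locally constant, then $m_{l+2}$ is holomorphic. Thus $|m_{l+2}|^2$ is a bounded subharmonic function, globally defined on the punctured compact Riemann surface $Y^\circ$. It is therefore constant, and $m_{l+2}$ is locally constant. By induction, $\mu=dS\otimes\rho$ in each chart, and $\rho$ is invariant under parallel transport. If an angle $\alpha$ is not in $\pi\mathbb Q$, then $\rho$ is invariant under the irrational rotation by $2\alpha$, and so it is uniform.
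\end{proof}

\subsection*{Splitting by directions.}
On the unfolding the direction $\theta$ is globally defined. We write $\mu=\int\mu_\theta\,d\rho(\theta)$ with probability measures $\mu_\theta$ on $Y^\circ$. For $\rho$-almost every $\theta$,
\begin{equation}\label{inv}
\int dF(e^{i\theta})\,d\mu_\theta=0
\end{equation}
for all $F\in C_c^\infty(Y^\circ)$. By a cut-off and dominated convergence, \eqref{inv} extends to Lipschitz functions $F$ that are smooth on $Y^\circ$ and vanish at the vertices.

If $\theta\notin\mathcal E$, the separatrices have infinite length, so by \eqref{inv} they carry no mass. Then $\mu_\theta$ is invariant under the flow, and unique ergodicity gives
\begin{equation}\label{UE}
\mu_\theta=dS\qquad\text{for $\rho$-almost every }\theta\notin\mathcal E.
\end{equation}

\section{Summing the variations over a spectral window}\label{secW}
\subsection*{Families of metrics.}
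All our statements are local in the parameter, so let $t$ run over a small ball $U$ centered at $t_0$. We first define maps $\phi_t:P_{t_0}\to P_t$. In case (F3), $\phi_t$ is the linear stretch. In the other cases, let $S_{i,t}$ be the complex affine map taking the $i$-th side of $P_{t_0}$ to that of $P_t$, and put
\[\phi_t(x)=x+\sum_i\chi_i(x)\big(S_{i,t}(x)-x\big).\]
Here $\chi_i$ is smooth off the vertices and equals $1$ near the open $i$-th side. It vanishes near the other open sides and near the vertices not on the $i$-th side. Near the common vertex of the sides $i$ and $i+1$, we require that $\chi_i+\chi_{i+1}=1$ and that $\chi_i$ depend only on the polar angle.

Since $S_{i,t}$ and $S_{i+1,t}$ agree at that vertex, $\phi_t-\mathrm{id}$ has Lipschitz constant $O(|t-t_0|)$. So $\phi_t$ is a bi-Lipschitz map onto $P_t$. It lifts to a map $Y_{t_0}\to Y_t$ that is smooth off the vertices.

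Let $L(t)$ be any smooth positive function, and put
\[g_t=L(t)^{-2}\phi_t^*|dx|^2 .\]
These flat conical metrics are uniformly equivalent, and their derivatives in $t$ are bounded. Let $\delta$ denote a directional derivative in $t$, and let $A=\delta\phi_t\circ\phi_t^{-1}$ be the shift vector. On unit vectors we have
\begin{equation}\label{dg}
\delta g(e,e)=2\Big(\sigma_A(x,e)-\frac{\delta L}L\Big),\qquad\text{where }\sigma_A(x,e)=e\cdot\nabla_eA(x).
\end{equation}
The function $\sigma_A$ is computed in $P_t$ and lifted to $Y_t$.

In this section and the next, $\Delta$, its eigenvalues and all norms refer to $g_t$. Put $a_t(u,\psi)=\int\nabla u\cdot\nabla\bar\psi$ and $b_t(u,\psi)=\int u\bar\psi$. For $E\ge1$, the polarized Hadamard variation is $Q_E=E^{-1}\delta a-\delta b$, that is,
\begin{equation}\label{Q}
Q_E(u,\psi)=\int_Y\Big[-E^{-1}\delta g(\nabla u,\nabla\bar\psi)+\tfrac12\operatorname{tr}\delta g\,\big(E^{-1}\nabla u\cdot\nabla\bar\psi-u\bar\psi\big)\Big].
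\end{equation}
For a simple eigenvalue one has $Q_\lambda(u,u)=\delta\lambda/\lambda$. We measure the size of $Q_E(u,\cdot)$ on quasimodes by
\[\varepsilon_E(u)=\max_{\delta=\partial/\partial t_i}\ \sup_{\|\psi\|_E\le1}|Q_E(u,\psi)|,\qquad\|\psi\|_E=\|(1+|\Delta-E|)\psi\|.\]

\begin{prop}\label{wegner}
Let $E_k\to\infty$. For typical $t\in U$, every $D\in\mathbb N$ and every orthonormal eigenbasis $\{w_j\}$ of $\Delta$ in $L^2(Y)$, with eigenvalues $\lambda_j$,
\[\liminf_{k\to\infty}\sum_{|\lambda_j-E_k|\le D}\varepsilon_{E_k}(w_j)^2<\infty .\]
\end{prop}

The proof occupies the rest of the section. It suffices to treat one value of $D$. Let $E\ge8D$.

\subsection*{Variation of the resolvent.}
Put $R=E(\Delta+E)^{-1}$, and let $\varrho$ be the area density of $g_t$ with respect to $g_{t_0}$. The operator $K=\varrho^{1/2}R\varrho^{-1/2}$ is compact and self-adjoint in the fixed space $L^2(Y,g_{t_0})$. Its eigenvectors are $\varrho^{1/2}w_j$, with eigenvalues $\kappa_j=E/(\lambda_j+E)$.

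We have $K=\varrho^{1/2}T^{-1}\varrho^{1/2}$, where $T:H^1\to H^{-1}$ is the operator of the form $E^{-1}a_t+b_t$. Equip $H^1$ with the norm $\|\psi\|_*=\|(1+\Delta/E)^{1/2}\psi\|$. These norms are equivalent for different $t$, uniformly in $E$. In them $T^{-1}$ and the $t$-derivatives of $T$ are bounded uniformly in $E$. Hence $K$ is smooth in $t$ in the operator norm, and
\[\|\delta K\|+\|\delta^2K\|\le C\]
with $C$ independent of $E$. Differentiating the product, we find
\[\langle\delta K\,\varrho^{1/2}u,\varrho^{1/2}\psi\rangle=\tfrac12\delta b(Ru,\psi)+\tfrac12\delta b(u,R\psi)-(E^{-1}\delta a+\delta b)(Ru,R\psi).\]
By the spectral theorem, $\|\psi\|_*\le2\|\psi\|_E$ and $\|(R-\frac12)\psi\|_*\le E^{-1}\|\psi\|_E$. Replacing $R$ by $\frac12$ gives
\begin{equation}\label{KQ}
\langle\delta K\,\varrho^{1/2}u,\varrho^{1/2}\psi\rangle=-\tfrac14Q_E(u,\psi)+O\big(E^{-1}\|u\|_E\|\psi\|_E\big).
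\end{equation}

\subsection*{Second variation of the trace.}
Fix $\eta\in C_c^\infty(-2,2)$ with $0\le\eta\le1$ and $\eta=1$ on $[-1,1]$. Define a convex function $f$ by
\[f''(\kappa)=\eta\big(E(\kappa-\tfrac12)/D\big),\qquad f(\kappa)=0\ \text{ for }\kappa\le\tfrac14 .\]
On $[0,1]$ we have $0\le f,f'\le4D/E$. By Weyl's law and the minimax principle, at most $CE$ of the $\kappa_j$ exceed $\frac14$. So $f(K)$ and $f'(K)$ have rank at most $CE$, and they are continuously differentiable in trace norm.

The Daleckii--Krein formula \cite{DK} states that, for smooth $F$, the matrix of $\delta F(K)$ in an eigenbasis of $K$ is $F[\kappa_i,\kappa_j](\delta K)_{ij}$. Here $F[\kappa,\kappa']$ is the mean value of $F'$ between $\kappa$ and $\kappa'$. Applying it to $f$ and then to $f'$, we obtain
\begin{equation}\label{second}
\delta^2\operatorname{Tr}f(K)-\operatorname{Tr}\big(f'(K)\,\delta^2K\big)=\sum_{i,j}f'[\kappa_i,\kappa_j]\,|(\delta K)_{ij}|^2 .
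\end{equation}
Let $W_E(t)$ be the sum of these expressions over the coordinate derivatives $\delta$. The left side of \eqref{second} shows that $W_E$ is continuous and independent of the basis. The right side shows that $W_E\ge0$.

The second trace in \eqref{second} is at most $CD$ in absolute value. As $E\to\infty$, the function $Ef(\kappa)$ tends uniformly to $D(\kappa-\frac12)_+\int\eta$. By Weyl's law, $\operatorname{Tr}f(K)$ therefore converges boundedly to $cD\operatorname{Area}(Y,g_t)$, where $c$ is a constant. This limit is smooth in $t$. Multiply \eqref{second} by a test function $\zeta$, move $\delta^2$ onto $\zeta$, pass to the limit and move $\delta^2$ back. The result is
\begin{equation}\label{mean}
\limsup_{E\to\infty}\int\zeta\,W_E\,dt\le C_0D\int\zeta\,dt,\qquad0\le\zeta\in C_c^\infty(U),
\end{equation}
with $C_0>0$ independent of $\zeta$.

By Fatou's lemma, $\liminf_kW_{E_k}(t)<\infty$ almost everywhere. Moreover, \eqref{mean} shows that each open set $\bigcup_{k\ge k_0}\{W_{E_k}<2C_0D\}$ is dense. So the lower limit is finite for typical $t$.

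\subsection*{Completing the proof of Proposition \ref{wegner}.}
For every $i$ we have $|\kappa_i-\frac12|\le|\lambda_i-E|/(2E)$. Let $|\lambda_j-E|\le D$. Then $f''=1$ within distance $D/(2E)$ of $\kappa_j$, while $|\kappa_i-\kappa_j|\le(D+|\lambda_i-E|)/(2E)$. Hence
\[f'[\kappa_i,\kappa_j]\ge\frac D{D+|\lambda_i-E|}\ge\frac1{1+|\lambda_i-E|}.\]
On the other hand, \eqref{KQ} and the Cauchy--Schwarz inequality give
\[\sup_{\|\psi\|_E\le1}|Q_E(w_j,\psi)|^2\le32\sum_i\frac{|(\delta K)_{ij}|^2}{1+|\lambda_i-E|}+\frac{CD^2}{E^2}.\]
The window contains at most $CE$ eigenvalues. Therefore
\[\sum_{|\lambda_j-E|\le D}\varepsilon_E(w_j)^2\le32\,W_E(t)+CD^2/E,\]
and the proposition follows. \qed

\section{Eigenfunctions attached to a periodic trajectory}\label{secAlt}
\subsection*{Quasimodes on a strip.}
Suppose that $P_t$ has a periodic trajectory of length $L(t)$. In the metric $g_t$ its lift $\gamma$ has length $1$. The nearby parallel geodesics define a local isometry
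\[\iota:(\mathbb R/\mathbb Z)\times I\to Y^\circ,\qquad(s,y)\mapsto\iota(s,y),\]
where $I$ is a short closed interval around $0$. Its lift $\hat\iota=(\iota,\partial_s\iota)$ to the unit bundle is injective.

An element $g\ne1$ of $G$ can preserve the oriented geodesic $\gamma$ only if it reverses the orientation of $Y$. It then acts by $y\mapsto-y$ and moves the neighboring geodesics. So, after a small parallel shift of $\gamma$ and a shortening of $I$, the images of the maps $g\hat\iota$, $g\in G$, are disjoint.

Fix a real smooth function $\chi\ne0$, supported inside $I$, with $\int\chi=0$. Put
\[E_k=(2\pi k)^2,\qquad\psi_k^0=\iota_*\big(\chi(y)e^{2\pi iks}\big),\qquad\psi_k=\sum_{g\in G}\epsilon(g)\,\psi_k^0\circ g,\]
where $\iota_*$ sums over preimages. Locally, $\psi_k$ is a finite sum of plane waves with smooth amplitudes and distinct directions. The function $(\Delta-E_k)\psi_k$ has the same form, with $-\chi''$ in place of $\chi$. By the Riemann--Lebesgue lemma,
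\begin{equation}\label{quasi}
\|\psi_k\|^2\to|G|\,\|\chi\|^2,\qquad\|(\Delta-E_k)\psi_k\|^2\to|G|\,\|\chi''\|^2 .
\end{equation}

\subsection*{Differentiating inside a spectral window.}
\begin{lemma}\label{codim}
Let $Y$ be a translation surface, $m\ge1$ and $1\le D\le E$. Let $\mathcal H$ be a space spanned by eigenfunctions with eigenvalues in $[E-D,E+D]$. There is a subspace $\mathcal H^{(m)}\subset\mathcal H$ of codimension at most $c_m$ on which
\[\big\|(-2iE^{-1/2}\partial_x)^mv\big\|_E\le2^{m/2}(1+D)\|v\|.\]
The number $c_m\ge1$ depends only on $m$ and the cone angles.
\end{lemma}
\begin{proof}
Take polar coordinates $(r,\varphi)$ at a vertex of angle $2\pi q$. By separation of variables, every $v\in\mathcal H$ is a convergent series in the functions
\[r^{|l|/q+2p}e^{il\varphi/q},\qquad l\in\mathbb Z,\quad p=0,1,\dots,\]
and this series can be differentiated termwise. Define $\mathcal H^{(m)}$ by the vanishing, at all vertices, of the coefficients with $|l|/q+2p<m+4$.

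Let $v\in\mathcal H^{(m)}$. Then $\partial_x^mv$ lies in $H^1(Y)$, and $\Delta\partial_x^mv=\partial_x^m\Delta v$ lies in $L^2(Y)$. So $\partial_x^mv$ belongs to the Friedrichs domain. Both $F=v$ and $F=(\Delta-E)v$ belong to $\mathcal H$ and are $O(r^{m+2})$ at the vertices. We may therefore integrate by parts without boundary terms:
\[\|(2\partial_x)^mF\|^2=\langle\Delta^mF,F\rangle\le(2E)^m\|F\|^2.\]
It remains to use $\|(\Delta-E)v\|\le D\|v\|$.
\end{proof}

\subsection*{Sparse and crowded windows.}
\begin{prop}\label{alt}
Let $L$ be a smooth positive function on an open set of parameters. For typical $t$ in this set the following holds. For each periodic trajectory of $P_t$ of length $L(t)$, there are integers $k\to\infty$ and eigenfunctions $u_{j(k)}$ with $\lambda_{j(k)}=E_k+O(1)$ and with a quantum limit $\mu$, for which one of two statements is true.
\begin{itemize}
\item[(a)] We have $\inf_k|\langle u_{j(k)},\psi_k^0\rangle|>0$, and $\mu$ gives positive mass to the band of the trajectory.
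\item[(b)] For every variation $\delta$ we have $\int\sigma_A\,d\mu=\delta L/L$. In cases {\rm(F2), (F3)}, moreover,
\begin{equation}\label{balance}
\int\sigma_A(x,e^{i\theta})\,d\mu_\theta(x)=\frac{\delta L}L\qquad\text{for $\rho$-almost every }\theta.
\end{equation}
\end{itemize}
\end{prop}
\begin{proof}
Let $t$ be as in Proposition \ref{wegner}. Fix an integer $D>2\|\chi''\|/\|\chi\|$. Let $J_k$ be the set of indices of those $u_j$ for which $|\lambda_j-E_k|\le D$. We complete $\{u_j\}$ to an eigenbasis of $L^2(Y)$ and pass to a subsequence of $k$ along which
\begin{equation}\label{bdd}
\sum_{j\in J_k}\varepsilon_{E_k}(u_j)^2\le C.
\end{equation}
The function $\psi_k$ lies in the closed span of the $u_j$. By \eqref{quasi}, for large $k$,
\begin{equation}\label{overlap}
\sum_{j\in J_k}|\langle u_j,\psi_k\rangle|^2\ge\|\psi_k\|^2-D^{-2}\|(\Delta-E_k)\psi_k\|^2\ge\tfrac12|G|\,\|\chi\|^2.
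\end{equation}
Along a further subsequence, $|J_k|$ is either bounded or tends to infinity.

\emph{Suppose that $|J_k|$ is bounded.} Since $\langle u_j,\psi_k\rangle=|G|\langle u_j,\psi_k^0\rangle$, inequality \eqref{overlap} gives $j(k)\in J_k$ with $|\langle u_{j(k)},\psi^0_k\rangle|\ge c>0$. Pass to a subsequence with a quantum limit $\mu$. Let $a\in C_c^\infty(T^*Y^\circ)$ satisfy $0\le a\le1$ and equal $1$ near the compact image of $\hat\iota$. Then $\|\operatorname{Op}_\hbar(a)\psi_k^0-\psi_k^0\|\to0$ and $\|\psi_k^0\|\to\|\chi\|$. Hence $c^2\le\|\chi\|^2\int a^2d\mu$. Shrinking the support of $a$ proves (a).

\emph{Suppose that $|J_k|\to\infty$.} In case (F1), \eqref{bdd} gives $j(k)\in J_k$ with $\varepsilon_{E_k}(u_{j(k)})\to0$. In cases (F2), (F3), apply Lemma \ref{codim} to the span $\mathcal H_k$ of the $u_j$, $j\in J_k$. The sum $\sum_{j\in J_k}\operatorname{dist}(u_j,\mathcal H_k^{(m)})^2$ equals the codimension of $\mathcal H_k^{(m)}$. So the numbers
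\[\varepsilon_{E_k}(u_j)^2+\sum_{m\ge1}2^{-m}c_m^{-1}\operatorname{dist}(u_j,\mathcal H_k^{(m)})^2,\qquad j\in J_k,\]
have a bounded sum. Choose $j(k)$ to minimize them; the minimum tends to zero. Write $u=u_{j(k)}$ and pass to a subsequence with a quantum limit $\mu$.

Fix $m\ge0$, with $m=0$ in case (F1). Let $v$ be the orthogonal projection of $u$ to $\mathcal H_k^{(m)}$, with $v=u$ if $m=0$. Put $\psi=(-2iE_k^{-1/2}\partial_x)^mv$. Then $\|\psi\|_{E_k}$ is bounded, and therefore
\[Q_{E_k}(u,\psi)\to0.\]

We now compute this limit from \eqref{Q}. The norm $\|\psi\|_*$ is bounded, so by Lemma \ref{vertex} the $r$-neighborhoods of the vertices contribute at most $C\sqrt r+o(1)$. Next, $v-u$ lies in $\mathcal H_k$ and tends to zero in $L^2$. By elliptic estimates, all its semiclassical derivatives tend to zero in $L^2_{\rm loc}(Y^\circ)$. Thus, away from the vertices, we may replace $v$ by $u$. The operator $-2iE_k^{-1/2}\partial_x$ has symbol $e^{-i\theta}$ on the unit bundle, and the term of \eqref{Q} containing $\operatorname{tr}\delta g$ has symbol zero there. Letting $k\to\infty$ and then $r\to0$, we obtain
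\[\int e^{im\theta}\,\delta g(e,e)\,d\mu=0.\]
By \eqref{dg}, the case $m=0$ is the first claim of (b). On the unfolding this identity holds for all $m\ge0$. So the real measure $\delta g(e,e)\mu$ has zero projection to the circle of directions, which is \eqref{balance}.
\end{proof}

The left side of \eqref{balance} does not depend on the choice of the maps $\phi_t$. Indeed, two shift vectors for the same variation differ by a Lipschitz vector field $B$ on $Y$, smooth on $Y^\circ$ and zero at the vertices, and \eqref{inv} applies to $F=B\cdot e^{i\theta}$.

In each of the following proofs the lengths of the relevant trajectories are values of countably many functions $L$. So for typical $t$ Proposition \ref{alt} holds for all of them at once.

\section{General polygons: proof of Theorem \ref{thC}}\label{secC}
Let $\mathcal C\subset\mathbb C^n$ be the set of all $(v_1,\dots,v_n)$ with $v_i\ne v_{i+1}$ for each $i$ modulo $n$. It is connected. For a finite sequence $w$ of sides, let $Z_w$ be the image of the origin under the product of the reflections in their lines. It is a real analytic function on $\mathcal C$. If a closed geodesic of $X$ crosses the sides in the order $w$, this product is a translation, and the length of the geodesic is $|Z_w|$. We take $L=|Z_w|$ on the set where $Z_w\ne0$.

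The ratio $L^2/|P|$ is not constant on any open set. Otherwise $|Z_w|^2$ would be a nonzero constant multiple of the signed area on all of $\mathcal C$. This is impossible, since the signed area changes sign under complex conjugation. So a typical polygon has, for each $w$ with $Z_w\neq0$, a variation with
\begin{equation}\label{transv}
\frac{\delta L}L\ne\frac{\delta|P|}{2|P|}.
\end{equation}

Let $P$ be typical with a periodic trajectory, and let $\mu$ be given by Proposition \ref{alt}. In case (a), $\mu$ charges a band, so it is not the Liouville measure. In case (b) the same follows from \eqref{transv}, because the Liouville mean of $\sigma_A$ is
\[\frac1{2|P|}\int_P\operatorname{div}A=\frac{\delta|P|}{2|P|}.\]
A typical polygon is not rational. By Lemma \ref{uniform}, the projection of $\mu$ is not uniform. \qed

\section{Right-angled polygons: proof of Theorem \ref{thA}}\label{secA}
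\subsection*{Concentration of the directions.}
In a family (F3), the closed geodesics of $Y_t$ are the images of those of $Y_1$. The latter have countably many period vectors $(p,q)$, and $L(t)=(t^2p^2+q^2)^{1/2}$. For $\delta=t\partial_t$ we have
\[A=(x_1,0),\qquad\sigma_A=\cos^2\theta,\qquad\delta L/L=\cos^2\theta_0.\]
In case (a) of Proposition \ref{alt} there is nothing to prove. In case (b), \eqref{balance} says that $\rho$ is carried by $\pm\theta_0,\pi\pm\theta_0$. This proves (i).

\subsection*{Variations of the sides and cohomology.}
Consider a right-angled family (F2). Its parameters split into the abscissae $h'$ of the vertical sides and the ordinates $h''$ of the horizontal sides. The sphere $X$ has $n$ cone points, with angles $\pi$ and $3\pi$. The unfolding $Y$ is its double cover, branched at all of them, and the deck transformation $\tau\in G$ is the half-turn. Hence $\dim H^1(Y;\mathbb R)=n-2$.

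The lifts of the sides form the $1$-skeleton of $Y$. So for $c\in H_1(Y;\mathbb R)$ the periods $p_c=\int_cdx_1$ and $q_c=\int_cdx_2$ are linear forms in $h'$ and in $h''$, respectively. The length of a closed geodesic $\gamma$ is $L=(p_\gamma^2+q_\gamma^2)^{1/2}$.

Let $\gamma$ have direction $e_0=e^{i\theta_0}$ with $\cos\theta_0\sin\theta_0\ne0$. To a variation $\delta$ we assign the form
\[\beta_\delta=\cos\theta_0\,\delta(\phi_t^*dx_1)+\sin\theta_0\,\delta(\phi_t^*dx_2),\]
regarded as a form on $Y_t$. It is smooth on $Y^\circ$ and is locally the differential of a Lipschitz function on $Y$. We have
\[\sigma_A(x,e_0)=\beta_\delta(e_0),\qquad\int_c\beta_\delta=\cos\theta_0\,\delta p_c+\sin\theta_0\,\delta q_c,\qquad\int_\gamma\beta_\delta=\delta L.\]

The two lifts of a side of length $\ell_i$ form a closed curve. The period of $\beta_\delta$ over it is $\pm2\cos\theta_0\,\delta\ell_i$ or $\pm2\sin\theta_0\,\delta\ell_i$. The vectors $(\delta\ell_1,\dots,\delta\ell_n)$ fill a space of dimension $n-2$. Therefore \emph{the classes of the forms $\beta_\delta$ exhaust $H^1(Y;\mathbb R)$}. In particular, a class $c$ is determined by the pair of linear forms $p_c,q_c$.

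\subsection*{Concentration on the band.}
Again only case (b) needs an argument. The horizontal stretch is one of the variations in (F2), and by the remark after Proposition \ref{alt} we may use $A=(x_1,0)$ for it. As above, $\rho$ is carried by the $G$-orbit of $\theta_0$. By $G$-invariance it suffices to locate the measure $\mu_0:=\mu_{\theta_0}$.

This measure is $\tau$-invariant, because $\mu$ is invariant under $\tau$ and under $e\mapsto-e$. It follows that $\int dF(e_0)\,d\mu_0=0$ for \emph{every} Lipschitz $F$ on $Y$ that is smooth on $Y^\circ$. Indeed, if $F$ is $\tau$-even, the integrand is $\tau$-odd. If $F$ is $\tau$-odd, it vanishes at the vertices and \eqref{inv} applies.

Every smooth closed form $\beta$ with compact support in $Y^\circ$ can be written as $\beta_\delta+dF$ with such an $F$. So \eqref{balance} gives
\begin{equation}\label{homol}
\int\beta(e_0)\,d\mu_0=\frac1L\int_\gamma\beta .
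\end{equation}
We now recover the support of $\mu_0$ from its homology class, an idea due to Katok \cite{Kat}.

The saddle connections parallel to $\gamma$ cut $Y$ into cylinders of closed geodesics and minimal components (\cite{St}, \S11; \cite{MT}). In a minimal component every infinite half-trajectory is dense. Closing up a recurrent trajectory, we find in such a component a simple closed curve $c\subset Y^\circ$ transversal to $e_0$. It meets every trajectory of the component.

Let $s$ be the flow time from $c$ in a thin neighborhood of $c$. Take $\beta=\zeta(s)\,ds$, where $\zeta\ge0$ is a bump function with $\zeta(0)>0$. This form vanishes on $\gamma$, so by \eqref{homol} the measure $\mu_0$ vanishes near $c$. By \eqref{inv}, its support is a union of trajectories. Hence $\mu_0$ vanishes in the whole open component.

Thus $\mu_0$ is carried by the cylinders and saddle connections parallel to $\gamma$. For a typical polygon, Lemma \ref{one} of the Appendix shows that all of them project to the closure of the cylinder of $\gamma$ in $X$. So in case (b) the band carries all the mass of $\mu$. This proves (ii). \qed

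\section{Rational polygons: proof of Theorem \ref{thB}}\label{secB}
\subsection*{Perpendicular trajectories.}
We use a classical construction (see \cite{MT}). On $Y$, consider the flow normal to a lifted side. By Poincar\'e recurrence, almost every point of this side returns to it. The corresponding billiard trajectory meets the side at a right angle twice, and so it is periodic. Its length $L$ is a rational multiple of the distance between the line of the side and a parallel unfolded image of that line. Hence $L$ is the value of one of countably many \emph{linear} forms in $h=(h_1,\dots,h_n)$.

The area $|P|$ is a quadratic form in $h$, and $\partial|P|/\partial h_i=\ell_i$ is the signed length of the $i$-th side. All the $\ell_i$ vanish exactly when the lines of the sides pass through one point. So this form has rank $n-2\ge2$, whereas $L^2$ has rank one. Consequently, a typical polygon has a variation satisfying \eqref{transv}. Let $\mu$ be given by Proposition \ref{alt} for a perpendicular trajectory.

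\subsection*{Case (a).}
The direction of a closed geodesic belongs to $\mathcal E$, so $\mu(\overline P\times\mathcal E)>0$. Suppose that the projection of $\mu$ is uniform. Choose $\iota$ so that $s=0$ lies on the side, and expand
\[V_k:=u_{j(k)}\circ\iota=\sum_lF_{k,l}(y)e^{2\pi ils},\qquad F_{k,l}''+\alpha_{k,l}F_{k,l}=0,\quad\alpha_{k,l}=\lambda_{j(k)}-(2\pi l)^2.\]
The functions $V_k$ are real and bounded in $L^2$. They are odd in $s$ in the Dirichlet case and even in the Neumann case. Accordingly, $F_{k,k}$ is purely imaginary or real. Since $\alpha_{k,k}$ is bounded, a subsequence of $F_{k,k}$ converges in $C^1(I)$ to a function $F$. By (a), $\int F\chi\ne0$.

The function $N=|F_{k,l}|^2$ satisfies $N'''+4\alpha_{k,l}N'=0$. For $|l|\ne k$ and large $k$ we have $|\alpha_{k,l}|\ge k$. So for every smooth $\zeta(y)$ supported inside $I$,
\[\Big|\iint\zeta'V_k^2\,ds\,dy-2\int\zeta'|F_{k,k}|^2dy\Big|\le\frac{\|\zeta'''\|_\infty}{4k}\|V_k\|^2\to0 .\]
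By our assumption $V_k^2$ tends weakly to a constant, so the double integral tends to zero. Hence $|F|$ is constant. Since $F$ is continuous and real up to a constant factor, $F$ is constant. This contradicts $\int\chi=0$.

\subsection*{Case (b).}
Suppose first that $G$ contains a rotation of order at least three. Then the mean of $ge\otimes ge$ over $G$ is half the identity matrix. So for every $\theta$,
\[\int_Y\sigma_A(x,e^{i\theta})\,dS=\frac{\delta|P|}{2|P|}.\]
By \eqref{balance} and \eqref{transv}, $\mu_\theta\ne dS$ for $\rho$-almost every $\theta$. Now \eqref{UE} gives $\rho(\mathcal E)=1$, and Lemma \ref{uniform} shows that the projection of $\mu$ is not uniform.

Otherwise, after a rotation, the family is right-angled. Take the trajectory to be vertical, so that $L$ depends only on $h''$. The horizontal stretch shows that $\rho$ is carried by $\pm\pi/2\in\mathcal E$. If the projection of $\mu$ is uniform, then Lemma \ref{uniform} and \eqref{balance} give
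\[\frac{\delta L}L=\frac1{|P|}\int_P\partial_{x_2}A_2=\frac{\delta|P|}{|P|}\]
for all variations of $h''$. This fails for typical $h$ unless the bilinear form $|P|(h',h'')$ is the product of $L(h'')$ and a linear form in $h'$. In that case $n-2\le2$, and the family consists of rectangles.

A typical $a\times b$ rectangle has simple spectrum. The eigenfunctions $\sin(\pi x_1/a)\sin(\pi kx_2/b)$, or the same products of cosines, give the required limit. \qed

\section{Appendix: saddle connections parallel to a band}
The following fact belongs to the classification of configurations of saddle connections in genus zero (\cite{Bo}; see also \cite{AEZ}). We prove it in the form used above, with the notation of Section \ref{secA}.

\begin{lemma}\label{one}
Let $P$ be a typical polygon of a right-angled family {\rm(F2)}, and let $\gamma$ be a closed geodesic not parallel to the sides. Then $X$ contains exactly one maximal cylinder parallel to $\gamma$, and every saddle connection parallel to $\gamma$ lies on its boundary.
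\end{lemma}
\begin{proof}
Discard the zero sets of all nonzero polynomials $p_cq_{c'}-p_{c'}q_c$ with $c,c'\in H_1(Y;\mathbb Z)$. If the period vector of an integer class $c$ is parallel to $\gamma$, then $p_cq_\gamma=p_\gamma q_c$ identically. Here $p_\gamma$ and $q_\gamma$ are nonzero forms in independent variables. Hence $(p_c,q_c)$ is a multiple of $(p_\gamma,q_\gamma)$, and $c$ is a multiple of the class of $\gamma$.

Let $X$ have $m$ saddle connections and $d\ge1$ maximal cylinders parallel to $\gamma$. The two lifts of a saddle connection, both oriented along $e_0$, add up to a $\tau$-odd cycle. These $m$ cycles are independent as chains, and their classes lie on a line. So their null-homologous combinations form a space of dimension at least $m-1$.

Each such combination bounds a $\tau$-odd combination of the components into which the lifted saddle connections cut $Y$. Only components $M$ with $\tau M\ne M$ can occur in it, and these embed in the sphere $X$. Such a component is not minimal: a closed transversal would separate the sphere, and no trajectory could cross it twice. So $M$ is a cylinder, and we conclude that $m-1\le d$.

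The core circles of the $d$ cylinders cut the sphere into $d+1$ pieces. Each piece contains a saddle connection on the boundary of an adjacent cylinder. Since $m\le d+1$, each piece contains exactly one saddle connection.

If $d\ge2$, some piece is adjacent to two cylinders. Each of them is then bounded on that side by a single bank of the same saddle connection. This saddle connection is therefore a loop that makes the angle $\pi$ on both sides at its vertex. But no cone angle of $X$ equals $2\pi$. Thus $d=1$, and both saddle connections lie on the boundary of the cylinder.
\end{proof}

\end{document}
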